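\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conv}[theorem]{Convention}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lmod}{\text{-}\mathrm{mod}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
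\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}
\newcommand{\Hhat}{\widehat{\mathcal{H}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bO}{\mathbb{O}}

\title{The finite group scheme of a $p$-cell}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C08, 18N10; Secondary 14L15, 14M15, 18M20.}
\keywords{p-cells, Hecke categories, 2-representation theory, finite group schemes, nilpotent orbits.}

\begin{document}

\begin{abstract}
We attach a finite group scheme with a $3$-cocycle to every two-sided $p$-cell of a finite Weyl group, for all types and all primes. Its subgroup schemes, together with trivialisations of the cocycle, classify the simple $2$-representations of the Hecke category with that apex, and they describe the shape of the cell.
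\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hecke algebra of a Weyl group $W$ is the Grothendieck ring of the Hecke category $\cH$, which can be built from parity sheaves, from bimodules or from diagrams. With coefficients of characteristic zero, the indecomposable objects $B_w$ give the Kazhdan--Lusztig (KL) basis, and their products partition $W$ into KL cells.

With coefficients of characteristic $p$ one obtains the $p$-canonical basis and the $p$-cells; see \cite{JW,J1}. The positivity properties behind the classical theory are then lost. For example, the naive $a$-function is not constant on $p$-cells \cite{EJ}, so the usual construction of the asymptotic Hecke category is unavailable.

\subsection{Cells: What lies behind them?}

Lusztig attached a finite group to each two-sided KL cell, and conjectured that the cell is described by equivariant vector bundles for this group \cite{Lu}. This was proved by Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}, with three exceptional cells requiring a $3$-cocycle \cite{Os}. Using these results, Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang classified the simple $2$-representations of $\cH$ in characteristic zero \cite{MMMTZ2}. The answer is in terms of subgroups of Lusztig's groups and $2$-cochains on them; see \cite{Mi} for a survey.

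In positive characteristic, attention has centred on the cells as sets. Jensen determined them in type $A$ and introduced $p$-families \cite{J1,J2}, and tables in small rank appear in \cite{EJ}. Miemietz, Roth and Tubbenhauer found the subregular and submaximal $p$-cells in classical types \cite{MRT}. One of their motivations was to prepare a modular version of the classification in \cite{MMMTZ2}. That classification is the subject of the present paper.

\subsection{Contribution of this article}

Let $\sG$ be the Langlands dual group in characteristic $p$, acting on its coadjoint representation $\fg^*$ (see Section~\ref{sec:geometry}).

\textbf{Main result.}
Let $W$ be any finite Weyl group, $p$ any prime and $J$ any two-sided $p$-cell. In Theorem~\ref{thm:main} we construct a finite group scheme $\Gamma$, a subquotient of the stabiliser of a nilpotent element of $\fg^*$, and a $3$-cocycle $\omega$ on $\Gamma$, with a bijection
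\[
\left\{\begin{array}{c}\text{simple $2$-representations}\\ \text{of $\cH$ with apex $J$}\end{array}\right\}\Big/\simeq
\quad\longleftrightarrow\quad
\left\{(H,\psi)\ \middle|\ \begin{array}{c}H\subseteq\Gamma,\\ d\psi=\omega|_H\end{array}\right\}\Big/\,\Gamma(\kk).
\]
Here $H$ runs over closed subgroup schemes. Moreover, each left $p$-cell in $J$ determines such a pair, and the intersection of a left and a right $p$-cell is indexed by the simple twisted biequivariant sheaves on $\Gamma$.

Thus the form of Lusztig's conjecture, and of the classification in \cite{MMMTZ2}, survives at every prime once finite groups are replaced by finite group schemes. The replacement is necessary. For the cell $\{w_0\}$ one can take for $\Gamma$ the spectrum of the mod $p$ Chow ring of a complex reductive group, and the number of simple $2$-representations can be infinite (Theorem~\ref{thm:top}). We also count the simple $2$-representations for the subregular $2$-cells of types $B_n$ and $C_n$ found in \cite{MRT} (Theorem~\ref{thm:subreg}).

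The construction is uniform and needs no knowledge of the $p$-canonical basis. We do not tabulate $(\Gamma,\omega)$ for all cells, and we do not prove that $\Gamma$ is a quotient of the whole stabiliser, as Lusztig's group is.

\subsection{The proof in a nutshell}

We first extract from $J$ a finite tensor category $\cT$ whose exact module categories are the simple $2$-representations with apex $J$. This step is formal, and is a variant of the double centraliser method of \cite{MMMTZ1}.

Next we realise $\cH$ by bimodules over a noncommutative Grothendieck--Springer resolution. The cell $J$ then has a support in the nilpotent cone. We prove that taking the fibre at a general point $\xi$ of this support is fully faithful on $\cT$, provided that the action of the scheme-theoretic stabiliser $\sG_\xi$ is remembered. The model for this step is the restriction of Harish-Chandra bimodules to an orbit \cite{LO,BL}. The geometric constructions come from \cite{Be1,Be2,BM,BR,MR}; see also \cite{Lo}. These sources restrict the characteristic in various ways, and the new $p$-cells of \cite{MRT} occur at bad primes, so we give proofs that work for all $p$.

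Finally, we run a Galois argument. A subgroup scheme of $\sG_\xi$ acts on a simple $\cT$-module category, and full faithfulness forces this action to generate all module endofunctors. The image of the action is $\Gamma$.

\subsection{Structure of this article}

Section~2 fixes notation and states the results that we quote. Sections~3, 4 and 5 carry out the three steps above. Section~6 treats the top cell and the subregular cells.

\section{Background}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$, and all categories and functors are $\kk$-linear.

\subsection{The Hecke category and its $2$-representations}

Fix a root datum with Weyl group $(W,S)$. As usual, we assume that its Cartan realisation $\mathfrak h$ over $\kk$ satisfies Demazure surjectivity. Let $R=\mathrm{Sym}(\mathfrak h^*)$, with $\mathfrak h^*$ in degree two. Let $\cH$ be the diagrammatic Hecke category \cite{EW}, in which we allow morphisms of all degrees. It is rigid, with $B_w^\vee=B_{w^{-1}}$ and $\End(\one)=R$. We write $x\leq_Ly$ if $B_y$ is a summand of $P\otimes B_x$ for some $P\in\cH$, and similarly for the right and two-sided preorders. The equivalence classes are the $p$-cells.

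We use two facts about Bott--Samelson objects $B_{\underline w}$. First, $\Hom(B_{\underline w},\one)$ is a free $R$-module, with a generator of degree $\mathrm{df}(e)=\#U0-\#D0$ for each subexpression $e$ of $\underline w$ whose product is the identity \cite{EW}. Second, the category of these objects is monoidally equivalent to Abe's category of Bott--Samelson $R$-bimodules \cite[Theorem 1.3]{Abe}. There each bimodule carries a $W$-indexed decomposition of its localisation, which morphisms must preserve.

\begin{conv}[Simplicity]
A full subcategory of an abelian category is \emph{closed} if it is closed under subquotients and finite sums. The closed subcategories of $A\lmod$, for $A$ finite-dimensional, are the categories $(A/I)\lmod$. A nonzero finite abelian module category $\cM$ over a rigid monoidal category is \emph{simple} if its only closed stable subcategories are $0$ and $\cM$. Equivalently, its projective objects form a simple (transitive) $2$-representation. We identify the two notions.
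\end{conv}

In a $2$-representation of $\cH$ we require $R_+$ to act nilpotently, as it does in any graded one. The central ideal generated by $R^W_+$ then kills every simple $2$-representation. These are therefore the simple $2$-representations of the fiat category $\Hbar=\cH/(R^W_+)$. The \emph{apex} is the unique maximal two-sided cell which acts nontrivially.

\begin{lemma}[{\cite[Theorem 2]{KMMZ}}]\label{lem:KMMZ}
In a simple $2$-representation $\cM$ of a fiat category, the objects of the apex send every object of the abelian category $\cM$ to a projective object.
\end{lemma}

\subsection{Useful tools from tensor categories}

A tensor functor is \emph{surjective} if every object of its target is a subquotient of an object in its image. For a module category $\cM$ over $\cT$, the category of right exact module endofunctors is denoted by $\cT^*_{\cM}$.

\begin{lemma}\label{lem:tensor}
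Let $\cT$ be a finite tensor category.
\begin{enumerate}
\item The category of modules over an algebra in $\cT$ is indecomposable and exact if and only if it is simple, if and only if the algebra is simple \cite[Theorem 7.1]{CST}.
\item Let $\cM$ be simple over $\cT$. Then $\cE=\cT^*_{\cM}$ is a finite tensor category with the same Frobenius--Perron dimension as $\cT$, and $\cE^*_{\cM}\simeq\cT$. The $2$-categories of exact module categories of $\cT$ and $\cE$ correspond \cite[Section 3]{EO}. One calls $\cT$ and $\cE$ \emph{Morita equivalent}.
\item If $\cM$ is also simple over a tensor subcategory $\cE'\subseteq\cE$, then $\cE^*_{\cM}\to(\cE')^*_{\cM}$ is surjective \cite[Theorem 3.46]{EO}.
\item A fully faithful tensor functor between finite tensor categories is an equivalence if it is surjective, or if the Frobenius--Perron dimensions agree \cite[Section 2]{EO}.
\end{enumerate}
\end{lemma}

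Let $\Gamma$ be a finite group scheme and $\omega\in Z^3(\Gamma,\mathbb G_m)$. The finite tensor category $\Coh(\Gamma,\omega)$ consists of coherent sheaves on $\Gamma$, with convolution as tensor product and with associator $\omega$. A \emph{pair} $(H,\psi)$ consists of a closed subgroup scheme $H$ and a $2$-cochain $\psi$ on $H$ with $d\psi=\omega|_H$, taken up to coboundaries. It defines a twisted group algebra $\kk^\psi H$ in $\Coh(\Gamma,\omega)$. Two pairs are \emph{conjugate} if their algebras become isomorphic after conjugation by a skyscraper sheaf $\delta_g$, $g\in\Gamma(\kk)$.

\begin{theorem}[{\cite[Sections 3 and 5]{Ge}, see also \cite{GS}}]\label{thm:gelaki}
Taking $\kk^\psi H$-modules gives a bijection from conjugacy classes of pairs to equivalence classes of indecomposable exact module categories over $\Coh(\Gamma,\omega)$.
\end{theorem}

\subsection{The coadjoint Grothendieck--Springer map}\label{sec:geometry}

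Let $\fg$ be the Lie algebra of the reductive $\kk$-group with the dual root datum. Its Cartan subalgebra is $\ft=\mathfrak h^*$, so $R=\kk[\ft^*]$. The coroot vectors $h_\alpha\in\ft$ are nonzero by Demazure surjectivity. Let $\sG$ be the simply connected cover of the derived group. Let $\sT\subseteq\sB\subseteq\sG$ be a maximal torus and the \emph{negative} Borel subgroup, $\fn\subseteq\fg$ the corresponding nilradical and $\nu=\dim\fn$.

Put $X=\sG\times^{\sB}\fn^\perp$. It has a projective map to $\fg^*$, and a smooth map to $\ft^*$ whose zero fibre we call $X_0$. Both $X$ and $X_0$ have trivial canonical bundle. The image of $X_0$ in $\fg^*$ is the \emph{nilpotent cone}, which has finitely many orbits in every characteristic \cite{Xue}. Put
\[
Z=X\times_{\fg^*}X,\qquad Z_0=X\times_{\fg^*}X_0 .
\]
Over each $\sG$-orbit in $(\sG/\sB)^2$ these schemes are vector bundles, of total dimension $\dim\fg$ and $2\nu$ respectively. So they have the expected dimension and agree with the derived fibre products. It also follows that the fibre of $X_0$ over a scheme point $x\in\fg^*$ has dimension at most
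\[
d(x)=\lfloor\nu-\tfrac12\dim x\rfloor ,
\]
where $\dim x$ is the dimension of the closure of $x$.

Let $X^{\mathrm{rs}}\subseteq X$ be the open set where no $h_\alpha$ vanishes. If $\eta\in\ft^*$ is nonzero on all $h_\alpha$, then $X\to\fg^*$ is \'etale at the $|W|$ points over $\eta$ fixed by $\sT$. These points therefore make up the fibre. Hence the part of $Z$ over $X^{\mathrm{rs}}$ is a disjoint union of copies of $X^{\mathrm{rs}}$ indexed by $W$.

The function $d$ is a monotone and comonotone perversity, so it defines a \emph{perverse} t-structure on $D^b\Coh(\fg^*)$ \cite{AB}. Write $\mathbb D$ for Grothendieck duality. A complex $M$ is perverse $\leq0$ if each stalk $M_x$ lies in degrees $\leq d(x)$. It is perverse $\geq0$ if each $(\mathbb DM)_x$ lies in degrees $\leq-\dim x-d(x)$. We regard $\RG$ of a sheaf on $X$, $X_0$ or $Z_0$ as a complex on $\fg^*$. The dual of $\RG(X_0,\cO(\lambda))$ is $\RG(X_0,\cO(-\lambda))[2\nu]$, so the bound on fibres shows that
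\begin{equation}\label{eq:AJ}
\RG(X_0,\cO(\lambda))\ \text{is perverse for every weight }\lambda .
\end{equation}
Scaling on $\fg^*$ gives a grading with $\fg$ in degree two. We write $\langle n\rangle$ for its shift, and ignore the grading unless it is mentioned.

\section{The tensor category of a $p$-cell}

Fix a two-sided $p$-cell $J$ and put $F=\bigoplus_{w\in J}B_w$.

\subsection{The abelian subquotient}

Let $\Hhat$ be the category of finite-dimensional contravariant functors on $\Hbar$. Its projective objects form $\Hbar$, and the tensor product extends to a right exact one on $\Hhat$. Objects of $\cH$ act exactly on both sides. Let $L_w$ be the simple top of $B_w$. The adjunction
\begin{equation}\label{eq:adj}
\Hom(B_y,P\otimes L_w)=\Hom(P^\vee\otimes B_y,L_w)
\end{equation}
shows that $L_y$ is a composition factor of some $P\otimes L_w$ exactly when $y\leq_Lw$. The same holds on the right.

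The Serre subcategories $\Hhat_{<J}\subseteq\Hhat_{\leq J}$ are thus ideals for the tensor product and for its derived functors. So
\[
\cC=\Hhat_{\leq J}/\Hhat_{<J}
\]
is a finite abelian category with a right exact tensor product. Its unit is the largest quotient of $\one$ in $\Hhat_{\leq J}$. By \eqref{eq:adj}, $B_w$ kills $\Hhat_{\leq J}$ if $w\not\leq J$, and $F$ kills $\Hhat_{<J}$. On the other hand, $F$ kills no nonzero object of $\cC$ from either side, because $B_y$ is a summand of $B_y\otimes B_y^\vee\otimes B_y$.

\begin{lemma}\label{lem:action}
Let $\cM$ and $\cN$ be simple $2$-representations with apex $J$.
\begin{enumerate}
\item Every $\cH$-module functor $\cM\to\cN$ is exact.
\item The action of $\cH$ extends to a right exact action of $\cC$, compatible with module functors.
\item No simple object of $\cC$ acts by zero on $\cM$.
\end{enumerate}
\end{lemma}
\begin{proof}
The objects killed by $F$ form a proper closed stable subcategory. So $F$ acts on $\cM$ and $\cN$ by faithful exact functors. By Lemma~\ref{lem:KMMZ}, it turns short exact sequences into split ones. This gives (a).

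The action extends to $\Hhat$ by taking cokernels. Let $P_\bullet$ be a projective resolution of an object of $\Hhat_{<J}$. Then $F\otimes P_\bullet$ is contractible, so $P_\bullet\otimes m$ is acyclic for all $m\in\cM$. This gives (b).

For (c), take a minimal nonzero closed subcategory of $\cC$ which is stable under $\cH$ on both sides. It contains all simple objects, because $J$ is a single cell. It is a simple $2$-representation of $\Hbar\boxtimes\Hbar^{\mathrm{rev}}$ with apex $J\times J$. For $L$ simple, $F\otimes L\otimes F$ is a nonzero projective object in it by Lemma~\ref{lem:KMMZ}. The additive closure of this object is stable, so it is a projective generator. If $L$ killed $\cM$, then every simple object of $\cC$ would kill $\cM$, and hence so would the unit.
\end{proof}

\subsection{The reduction to a finite tensor category}

Let $D$ be a simple quotient of the unit of $\cC$. Then $D\otimes D=D$. Call $M\in\cC$ a right $D$-module if $M\to M\otimes D$ is invertible, and similarly on the left. The right $D$-modules form a closed subcategory $\cC_D$. The $D$-bimodules form a closed subcategory
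\[
\cT={}_D\cC_D ,
\]
which is monoidal with unit $D$. It is our substitute for the asymptotic Hecke category.

\begin{lemma}\label{lem:reduction}
The category $\cC_D$ is a simple $2$-representation with apex $J$, and $\cT$ is a finite tensor category. The assignment $\cN\mapsto\Fun_{\cH}(\cC_D,\cN)$ is a bijection from simple $2$-representations with apex $J$ to indecomposable exact $\cT$-module categories, up to equivalence. It preserves categories of module functors.
\end{lemma}
\begin{proof}
Adjoints of $\cH$-module functors are module functors, since $\cH$ is rigid. Let $q$ be left adjoint to the inclusion of a nonzero closed stable subcategory of $\cC_D$. Then $q(M)=M\otimes q(D)$, so $q(D)$ is a nonzero quotient of $D$. Thus $q(D)=D$, and the subcategory is everything. So $\cC_D$ is simple, and its apex is $J$.

By Lemma~\ref{lem:action}(a) and (b), evaluation at $D$ gives
\begin{equation}\label{eq:fun}
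\Fun_{\cH}(\cC_D,\cN)\simeq\{n\in\cN\mid D\otimes n=n\}.
\end{equation}
In particular, $\cT^{\mathrm{rev}}$ is the category of module endofunctors of $\cC_D$. These are exact, so they have both adjoints. Hence $\cT$ is rigid, and it is finite with simple unit.

By Lemma~\ref{lem:action}(c) and \eqref{eq:fun}, there is a nonzero module functor $\cC_D\to\cN$. Its right adjoint is exact, and it is faithful because $\cN$ is simple. So $\cN$ is the category of modules in $\cC_D$ over a monad $A$, which is an algebra in $\cT$. Quotient algebras of $A$ give closed stable subcategories of $\cN$, so $A$ is simple.

Conversely, let $A$ be a simple algebra in $\cT$. A nonzero closed stable subcategory of the category of $A$-modules in $\cC_D$ defines, through its left adjoint, a nonzero quotient monad of $A$. This quotient is $A$, so the subcategory contains all free modules and is everything. We obtain a simple $2$-representation $\cN$ with apex $J$.

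The category $\Fun_{\cH}(\cC_D,\cN)$ consists of the $A$-modules in $\cT$. On both sides, module functors are given by bimodules in $\cT$. Now apply Lemma~\ref{lem:tensor}(a).
\end{proof}

\section{The nilpotent orbit of a $p$-cell}

Let $\cD=D^b\Coh^{\sG}(Z)$ and $\cD_0=D^b\Coh^{\sG}(Z_0)$, with their usual dg enhancements. Convolution $*$, defined using derived triple products, makes $\cD$ monoidal. It acts $\kk[\fg^*]$-linearly on $\cD_0$ and on $D^b\Coh(X)$. A subscript $0$ on an object denotes derived restriction to $Z_0$ or $X_0$. We write $\theta_\lambda\in\cD$ for $\cO(\lambda)$ on the diagonal, and $\pr\colon Z_0\to X$ for the first projection.

\subsection{The Hecke category on the Steinberg variety}

Let $s\in S$ have simple root $\alpha$ and minimal parabolic subgroup $\mathsf P_s$, with nilradical $\fn_s$. Put $X_s=\sG\times^{\mathsf P_s}\fn_s^\perp$ and let $\pi_s\colon X\to X_s$ be the natural map. In the $\mathbb P^1$-bundle $X_s\times_{\sG/\mathsf P_s}\sG/\sB$, the divisor $X$ is cut out by a section of $\cO(\alpha)$ of degree two. Hence $\pi_s^!=\pi_s^*\langle2\rangle$, and $\mathrm R\pi_{s*}\cO_X$ is an extension of $\cO\langle-2\rangle$ by $\cO$.

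Looking at a general fibre, an element of $R$ lies in the subsheaf $\cO$ exactly when it is $s$-invariant. If $\delta\in\ft$ is not invariant, its image in $\cO\langle-2\rangle$ is therefore a nonzero constant. Since $R=R^s\oplus R^s\delta$, we get
\begin{equation}\label{eq:push}
\mathrm R\pi_{s*}\cO_X=\cO_{X_s}\otimes_{R^s}R .
\end{equation}
Put $\cB_s=\cO_{X\times_{X_s}X}\langle1\rangle\in\cD$. It acts by the self-adjoint functor $\pi_s^*\pi_{s*}\langle1\rangle$. For an expression $\underline w=(s_1,\dots,s_n)$ put $\cB_{\underline w}=\cB_{s_1}*\dots*\cB_{s_n}$.

We compute morphisms by estimating weights. The \emph{height} of a weight is its pairing with $2\rho^\vee$.

\begin{lemma}\label{lem:weights}
Let $Y$ be $\sG/\sB$ or a Bott--Samelson variety, and let $Y^\circ$ be an open union of attracting cells for $2\rho^\vee$. Let $\cV$ be a $\sT$-equivariant vector bundle with the same weights as the cotangent bundle at each fixed point. Then all weights of $H^i(Y^\circ,\bigwedge^j\cV)$ have height $\leq0$. The part of height zero has weight zero and vanishes unless $i=j$. For $i=j$, its dimension is the number of fixed points in $Y^\circ$ with exactly $j$ positive cotangent weights.
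\end{lemma}
\begin{proof}
Filter by local cohomology along the cells. Write the tangent space at a fixed point as $T_+\oplus T_-$, according to the sign of the height. The local cohomology along the corresponding cell lies in degree $\dim T_-$, and has the weights of
\[
\textstyle\mathrm{Sym}(T_+^*)\otimes\mathrm{Sym}(T_-)\otimes\det T_-\otimes\bigwedge^j(T_+^*\oplus T_-^*).
\]
These have height $\leq0$. Height zero occurs only for $j=\dim T_-$, on the line $\det T_-\otimes\det T_-^*$.
\end{proof}

\begin{lemma}\label{lem:hom}
If $\lambda\neq0$ is dominant, then $\RHom_{\cD}(\cB_{\underline w},\theta_\lambda)=0$. The complex $\RHom_{\cD}(\cB_{\underline w},\one)$ lies in cohomological degree zero, and is isomorphic to $\Hom(B_{\underline w},\one)$ as a graded $R$-module.
\end{lemma}
\begin{proof}
Put $V=\fn^\perp$. Fixing the first flag identifies $\sG$-equivariant sheaves on $Z$ with $\sB$-equivariant sheaves on a closed subscheme of $V\times\sG/\sB$. Let $U\subseteq\sG/\sB$ be the open cell attracted to the base point, and let $\Lambda$ be the coordinate ring of the part of this subscheme over $U$. The object $\cB_{\underline w}$ gives a complex $M$ of $\Lambda$-modules. We must compute the $\sB$-cohomology of $\RHom_\Lambda(M,\kk[V])\otimes\lambda$.

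Let $Y$ be the Bott--Samelson variety of $\underline w$ and $Y^\circ$ the preimage of $U$. Let $\cV$ be the sum of the $n$ relative cotangent line bundles of its tower of $\mathbb P^1$-bundles. By base change, $M\langle-n\rangle$ is the cohomology of the derived subscheme of $V\times Y^\circ$ cut out by $n$ successive equations with values in the duals of these line bundles. So $\kk\otimes^{\mathrm L}_{\kk[V]}M$ has a finite filtration with pieces
\[
\textstyle\RG(Y^\circ,\bigwedge^j\cV)[j]\langle n-2j\rangle ,
\]
or summands of these.

The fixed points of $Y^\circ$ are the subexpressions $e$ with product the identity. The $i$th cotangent weight is positive exactly when the $i$th decoration is $U1$ or $D0$. If this happens $j$ times, then $n-2j=\mathrm{df}(e)$, because $\#U1=\#D1$. By Lemma~\ref{lem:weights}, the cohomology of $\kk\otimes^{\mathrm L}_{\kk[V]}M$ has heights $\leq0$, and its part of height zero is $\bigoplus_e\kk\langle\mathrm{df}(e)\rangle$, in cohomological degree zero.

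The algebra $\kk\otimes^{\mathrm L}_{\kk[V]}\Lambda=\kk[U]\otimes\bigwedge^\bullet\fn$ has only negative heights, apart from the scalars. By the bar resolution, the last conclusion also holds for $\kk\otimes^{\mathrm L}_\Lambda M$. Now $\kk[V]=\mathrm{Sym}(\fg/\fn)$ has heights $\geq0$, and its part of height zero is $R$. Dualise a minimal graded free resolution of $\kk[V]\otimes^{\mathrm L}_\Lambda M$. We find that $\RHom_\Lambda(M,\kk[V])$ has heights $\geq0$, with height zero part $\bigoplus_eR\langle-\mathrm{df}(e)\rangle$ in cohomological degree zero.

A character of positive height has no $\sB$-cohomology, and $H^\bullet(\sB,\kk)=\kk$ \cite[II.4.10]{Ja}. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:embedding}
There is a fully faithful monoidal triangulated functor $K^b(\cH)\to\cD$ sending $B_s$ to $\cB_s$.
\end{lemma}
\begin{proof}
Put $\mathbb V(\cB)=\Gamma(X,\cB*\cO_X)^{\sG}$. By \eqref{eq:push} and $\kk[X]^{\sG}=R$, the bimodule $\mathbb V(\cB_{\underline w})$ is the Bott--Samelson bimodule, and $\cB_{\underline w}*\cO_X=\cO_X\otimes_R\mathbb V(\cB_{\underline w})$. The components of $Z$ over $X^{\mathrm{rs}}$ decompose its localisation. So $\mathbb V$ is a monoidal functor from the objects $\cB_{\underline w}$ to Abe's category.

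By self-adjointness and Lemma~\ref{lem:hom}, all $\RHom$ complexes between these objects lie in degree zero and are free over $R$, of the same graded rank as in $\cH$. By freeness, a morphism is determined by its restriction over $X^{\mathrm{rs}}$, and this restriction is determined by $\mathbb V$. Thus $\mathbb V$ is faithful, and it is full by comparing graded ranks. Its inverse extends to direct summands. Since all Ext groups in nonzero degrees vanish, it extends to bounded complexes.
\end{proof}

From now on we regard $K^b(\cH)$ as a subcategory of $\cD$.

\subsection{The perverse t-structure}

Let $T_s$ be the cone of the dot morphism $\one\to B_s$. These Rouquier complexes are invertible and satisfy the braid relations, and $\RHom(\one,T_w)=0$ for $1\neq w\in W$ \cite[Section 6]{ARV}.

In a $\mathbb P^1$-bundle over $X$, the divisor $X\times_{X_s}X$ is the sum of the diagonal and a second divisor $Z_s$. The ideal of $Z_s$ in this union is a trivial line bundle on the diagonal. By degrees, its inclusion and the restriction to the diagonal are the two dot morphisms, up to nonzero scalars. So $T_s=\cO_{Z_s}$, while $T_s^{-1}$ is the ideal of the diagonal. This ideal is $\cO_{Z_s}(s\lambda,-\lambda)$ for any $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=1$. Hence
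\[
T_s*\theta_{s\lambda}*T_s\cong\theta_\lambda\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1,\qquad
T_s*\theta_\lambda\cong\theta_\lambda*T_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0 .
\]
These are the Bernstein relations. As in \cite[Section 1]{BR}, we obtain an object of $\cD$, up to isomorphism, for each element of the braid group of $W_{\mathrm{ext}}=W\ltimes X^*(\sT)$. In particular we have $T_x$ for $x\in W_{\mathrm{ext}}$. We use the length function of \cite{BR}. For it, $\theta_\lambda=T_{t_\lambda}$ if $\lambda$ is dominant, and
\begin{equation}\label{eq:positive}
\theta_\lambda*T_{w_0}^{-1}=T_{t_\lambda w_0}\quad\text{if $\lambda$ is strictly dominant.}
\end{equation}
For $x\in Wt_\lambda W$, both $T_x$ and $(T_{x^{-1}})^{-1}$ have the form $b*\theta_\mu*b'$ with $b,b'$ in the finite braid group and $\mu\in W\lambda$. For $T_x$ we may take $\mu$ dominant.

The two actions of $R$ on $T_s$ differ by $s$. Together with \eqref{eq:push}, this gives
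\begin{equation}\label{eq:braid}
T_s*\cO_X\cong\cO_X,\qquad b*M_0\cong(b*M)_0
\end{equation}
for $s\in S$, every braid $b$ and every $M\in D^b\Coh(X)$.

For each simple reflection $t$ of $W_{\mathrm{ext}}$, the braid $T_t$ is conjugate to some $T_s$ with $s\in S$ \cite[Lemma 2.1.1]{BM}. Conjugating $B_s$ gives a self-dual object $B_t$ and distinguished triangles
\begin{equation}\label{eq:triangles}
\one\to B_t\to T_t,\qquad T_t^{-1}\to B_t\to\one,\qquad T_t^{-1}\to T_t\to C_t,
\end{equation}
where $C_t$ is an extension of $\one[1]$ by $\one$. An \emph{affine Bott--Samelson object} is a product of objects $B_t$ and objects $T_x$ with $l(x)=0$. Finally, put
\[
\Delta_x=((T_{x^{-1}})^{-1})_0,\qquad\nabla_x=(T_x)_0,
\]
and let $\cF\subseteq\cD_0$ be the triangulated subcategory generated by the $\nabla_w$ with $w\in W$.

\begin{lemma}\label{lem:tstructure}
There is a bounded t-structure on $\cD_0$, called perverse, such that $\cD_0^{\leq0}$ and $\cD_0^{\geq0}$ are generated under extensions by the $\Delta_x[n]$ and by the $\nabla_x[-n]$ respectively, for $n\geq0$. Moreover:
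\begin{enumerate}
\item $\cF$ is stable under truncation, and meets the heart in a Serre subcategory.
\item Affine Bott--Samelson objects act t-exactly.
\item $\RG\colon\cD_0\to D^b\Coh(\fg^*)$ is t-exact for the perverse t-structures.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1.} We show that $\RHom(\Delta_x,\nabla_y)$ is $\kk$ if $x=y$ and is zero otherwise.

Restriction to $Z_0$ has the effect $-\otimes^{\mathrm L}_R\kk$ on $\RHom$. If $y\notin W$, then $\RHom(\one,T_y)=\RHom(b^{-1}*b'^{-1},\theta_\mu)$ with $b,b'$ finite braids and $\mu\neq0$ dominant. This vanishes by Lemma~\ref{lem:hom}. So the claim holds for $x=1$, and hence whenever $l(x)=0$.

Let $x=tx'$ with $l(x')<l(x)$. The complex in question is $\RHom(\Delta_{x'},T_t*\nabla_y)$. If $l(ty)>l(y)$, it is $\RHom(\Delta_{x'},\nabla_{ty})$. If $l(ty)<l(y)$, then $x'\neq y$, and the third triangle in \eqref{eq:triangles} gives the same answer. We conclude by induction on $l(x)$.

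\textbf{Step 2.} We show that the $\nabla_x$ generate $\cD_0$.

By \eqref{eq:triangles}, the subcategory they generate is stable under the braid group. So it contains $\theta_\lambda*(B_{\underline w})_0$ for each reduced expression $\underline w$. This object is supported over the closure of the orbit in $(\sG/\sB)^2$ labelled by $w$. Over that orbit it is a line bundle on the corresponding stratum of $Z_0$. The stratum is a homogeneous vector bundle whose stabiliser is solvable with maximal torus $\sT$, and $\sT$ contracts its fibre. Its equivariant derived category is therefore generated by these line bundles, as $\lambda$ varies. Induction on the support finishes this step.

\textbf{Step 3.} Order $W_{\mathrm{ext}}$ by listing first $W$ by length, and then the other elements by length. By \eqref{eq:triangles} and induction, there is a morphism $\Delta_x\to\nabla_x$ whose cone is generated by the earlier $\nabla_y$, or equivalently by the earlier $\Delta_y$. So the $\nabla_x$ form a full exceptional collection with dual collection $\Delta_x$. Gluing along it gives the t-structure \cite[Section 2.1]{Be1}. Since $W$ is an initial segment, $\cF$ is the closed part of a recollement of t-structures, which gives (a).

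By \eqref{eq:triangles}, $T_t*\Delta_x$ lies in $\cD_0^{\leq0}$. So $T_t$ is right t-exact, and its adjoint $T_t^{-1}$ is left t-exact. The first two triangles now give (b). By \eqref{eq:braid}, each $\RG(\Delta_x)$ and $\RG(\nabla_x)$ is of the form $\RG(X_0,\cO(\mu))$. So (c) follows from \eqref{eq:AJ}.
\end{proof}

\subsection{Passing to bimodules}

In large characteristic the following bundle is due to Bezrukavnikov and Mirkovi\'c \cite{BM}. We obtain the necessary vanishing from Lemma~\ref{lem:tstructure}.

\begin{lemma}\label{lem:tilting}
Some finite direct sum $E$ of objects $K*\cO_X$, with $K$ affine Bott--Samelson, is a tilting vector bundle generating $D^b\Coh(X)$. Each $\RHom(E,K*\cO_X)$ is a projective $\End(E)$-module in degree zero, and $\End(E)$ is projective over $\kk[\fg^*]$. Moreover, $T_{w_0}^{-1}*E$ lies in degrees $\leq0$.
\end{lemma}
\begin{proof}
All morphisms on $X$ in this proof are non-equivariant.

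By the Koszul resolution of $X$ in $\sG/\sB\times\fg^*$, the derived fibre of $\RG(\cO_X)$ at $0\in\fg^*$ is filtered by the complexes $\RG(\sG/\sB,\bigwedge^j\cV)[j]$, where $\cV=\sG\times^{\sB}\fn$. A $\sG$-module with all heights $\leq0$ has all heights zero. So this fibre lies in degree zero by Lemma~\ref{lem:weights}.

Let $P=\Delta_1\otimes^{\mathrm L}_{\kk[\fg^*]}\kk\in\cD_0$. Then $\RG(P)$ is supported at $0$ and lies in degrees $\leq0$. As $d(0)=\nu$, it lies in perverse degrees $\leq-\nu$. So the perverse truncation $P'=\tau_{>-\nu}P$ satisfies $\RG(P')=0$. Since $\pr_*P$ is a finite complex of free $\cO_X$-modules, the morphism $\pr_*P\to\pr_*P'$ vanishes. Hence, for each affine Bott--Samelson object $K$, the truncation morphism
\[
\RG(K*P)\longrightarrow\RG(K*P')=\tau_{>-\nu}\RG(K*P)
\]
vanishes, and its target must be zero. This says that
\[
\RG(K*\cO_X)\otimes^{\mathrm L}_R\kk\otimes^{\mathrm L}_{\kk[\fg^*]}\kk
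\]
lies in degrees $\leq0$. By the graded Nakayama lemma, so does $\RG(K*\cO_X)$.

By adjunction, $\RHom(K*\cO_X,K'*\cO_X)$ lies in degrees $\leq0$ for all such $K,K'$. By Serre duality, its dual over $\kk[\fg^*]$ is the same complex with $K$ and $K'$ exchanged. So it is a projective $\kk[\fg^*]$-module in degree zero.

The objects $K*\cO_X$ generate all $\cO(\lambda)$, and finitely many $\cO(\lambda)$ generate $D^b\Coh(X)$. So a finite sum $E$ is a tilting generator. The module corresponding to $K*\cO_X$ has finite projective dimension and no higher extensions into $\End(E)$, so it is projective.

Each $T_x$ is an iterated extension of objects $K[n]$ with $n\geq0$. For strictly dominant $\lambda$, it follows, using \eqref{eq:positive}, that $\RG(\cO(\lambda)\otimes M)$ lies in degrees $\leq0$ for $M=E$, $E^\vee$ and $T_{w_0}^{-1}*E$. By ampleness these three complexes lie in degrees $\leq0$. In particular, $E$ is a vector bundle.
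\end{proof}

Put $\cA=\End(E)^{\mathrm{op}}$ and $\cA_0=\cA/R_+\cA$. The functor $\Phi(M)=\RHom(E,M*E)$ is monoidal, from $\cD$ to complexes of $\sG$-equivariant $\cA$-bimodules. Here and below, bimodules are central over $\kk[\fg^*]$. For $P\in\cH$, the bimodule $\Phi(P)$ lies in degree zero, and by rigidity it is projective on either side. By base change, $E\boxtimes E_0^\vee$ is a tilting generator on $Z_0$. So $\Phi(M)=\RHom(E,M*E_0)$ is an equivalence from $\cD_0$ to the bounded derived category of finitely generated equivariant $(\cA,\cA_0)$-bimodules.

Let $\cH_0=\cH\otimes_R\kk$. Then $\cF=K^b(\cH_0)$ by Lemma~\ref{lem:embedding}. As $\cF$ has a full exceptional collection, every cohomological functor of finite type on it is representable \cite{BK}. So $\cH_0$ has finite global dimension, and $\cF=D^b(\Hhat_0)$. Here $\Hhat_0\subseteq\Hhat$ is the closed subcategory of objects killed by the right action of $R_+$.

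\begin{lemma}\label{lem:exact}
\leavevmode
\begin{enumerate}
\item $\Phi\colon\cD_0\to D^b\Coh(\fg^*)$ is t-exact for the perverse t-structures.
\item For $N\in\Hhat_0$, the complex $\Phi(N)$ lies in ordinary degree zero.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:triangles}, $T_x*B_t$ is an extension of $T_x$ and $T_{xt}$, in some order. So by \eqref{eq:braid}, $T_x*E_0$ is an iterated extension of objects $(T_y*\cO_X)_0=\pr_*\nabla_y$. The complex
\[
\RHom(K*\cO_X,\pr_*\nabla_y)=\RG(K^\vee*\nabla_y)
\]
is perverse $\geq0$ by Lemma~\ref{lem:tstructure}. Hence so is $\Phi(\nabla_x)$. In the same way, $\Phi(\Delta_x)$ is perverse $\leq0$. This proves (a).

For (b), a projective resolution of $N$ shows that $\Phi(N)$ lies in degrees $\leq0$. Put $N'=T_{w_0}^{-1}*N\in\cF$. For $w\in W$ we have
\[
\RHom(\Delta_w,N')=\RHom(\nabla_{w_0w},N).
\]
This lies in degrees $\geq0$, since $\nabla_{w_0w}$ is a complex of projective objects in degrees $\leq0$. So $N'$ is perverse $\geq0$.

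Let $M=N'*E_0$. It is supported on $X_0$, by \eqref{eq:braid}. By (a), the stalk at $x$ of $\mathbb D\Phi(N')=\RHom(E^\vee,\mathbb DM)$ lies in degrees $\leq-\dim x-d(x)$. Since $E^\vee$ is also a tilting bundle, $\mathbb DM$ is recovered from this complex by a left derived tensor product. So the same bound holds for $(\mathbb DM)_z$ at each point $z\in X_0$ over $x$. But $\dim z\leq\dim x+d(x)$. Thus $(\mathbb DM)_z$ lies in degrees $\leq-\dim z$ for all $z$, and by local duality $M$ lies in degrees $\geq0$. By the last claim of Lemma~\ref{lem:tilting},
\[
\Phi(N)=\RHom(T_{w_0}^{-1}*E,M)
\]
lies in degrees $\geq0$.
\end{proof}

Extend $\Phi$ from $\cH$ to finitely generated $\cH$-modules by taking cokernels. By Lemma~\ref{lem:exact}(b), its higher derived functors vanish on the modules $P\otimes_R\kk$, and then on all of $\Hhat_0$. This includes all $L_w$. We therefore obtain an \emph{exact} faithful monoidal functor $\Phi$ from $\Hhat$ to equivariant bimodules over $\cA/R^W_+\cA$. The \emph{support} of an object is the support of its image in $\fg^*$. It is contained in the nilpotent cone.

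\subsection{Restricting to an orbit}

A subscript $\Sigma$ on a category denotes the subcategory of objects supported in $\Sigma\subseteq\fg^*$.

\begin{lemma}\label{lem:orbit}
Let $\Sigma$ be a closed union of nilpotent orbits, $\bO$ an orbit which is open in $\Sigma$, and $\partial=\Sigma\setminus\bO$. Then $\Phi$ induces a fully faithful functor, with closed image, from $(\Hhat_0)_\Sigma/(\Hhat_0)_\partial$ to equivariant coherent bimodules on $\fg^*\setminus\partial$.
\end{lemma}
\begin{proof}
We use two standard facts. First, suppose that a thick subcategory is stable under truncation for a bounded t-structure, and meets the heart in a Serre subcategory. Then the Verdier quotient inherits a t-structure, whose heart is the Serre quotient of the hearts. Second, if $\mathcal S$ and $\mathcal S'$ are Serre subcategories of $\cM$, then $\mathcal S/(\mathcal S\cap\mathcal S')\to\cM/\mathcal S'$ is fully faithful with closed image.

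By Lemma~\ref{lem:exact}, the first fact applies to subcategories defined by support. This holds for the perverse t-structure on $\cD_0$, and for both the perverse and the ordinary t-structure on $\cF=D^b(\Hhat_0)$.

The quotient $(\cD_0)_\Sigma/(\cD_0)_\partial$ is the category of complexes of equivariant $(\cA,\cA_0)$-bimodules on $\fg^*\setminus\partial$ with support in $\bO$. An equivariant sheaf with this support is filtered by vector bundles on $\bO$. So the perverse t-structure on this quotient is a shift of the ordinary one. By Lemma~\ref{lem:tstructure}(a) and the second fact, the perverse heart of $\cF_\Sigma/\cF_\partial$ embeds in the category of bimodules, fully faithfully and with closed image.

The functor $\cF_\Sigma/\cF_\partial\to(\cD_0)_\Sigma/(\cD_0)_\partial$ kills no nonzero object. Up to shift, it is t-exact for both t-structures on its source. So their hearts agree up to shift, and the ordinary heart is $(\Hhat_0)_\Sigma/(\Hhat_0)_\partial$.
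\end{proof}

We return to the cell $J$. If $y\leq w$ in the two-sided preorder, the support of $L_y$ is contained in that of $L_w$. So all $L_w$ with $w\in J$ have the same support $\Sigma$. Choose an orbit $\bO$ which is open in $\Sigma$, and a point $\xi\in\bO$ with scheme-theoretic stabiliser $\sG_\xi$. Write $\cA_\xi$ for the fibre of $\cA$ at $\xi$.

An algebra with an action of a group scheme $Q$ is \emph{$Q$-simple} if it has exactly two $Q$-stable ideals.

\begin{theorem}[Restriction of a $p$-cell]\label{thm:restriction}
\leavevmode
\begin{enumerate}
\item There are a $\sG_\xi$-simple quotient $A$ of $\cA_\xi$ and an exact, fully faithful monoidal functor from $\cT$ to $\sG_\xi$-equivariant $A$-bimodules.
\item For each left $p$-cell $\cL\subseteq J$ there is a simple quotient $D_{\cL}$ of the unit of $\cC$ with the following property. The simple right $D_{\cL}$-modules are the $L_w$ with $w\in\cL$, and the simple left $D_{\cL}$-modules are those with $w\in\cL^{-1}$.
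\end{enumerate}
\end{theorem}
\begin{proof}
For $y\leq J$, the restriction of $\Phi(L_y)$ to $\fg^*\setminus\partial$ is zero or simple, by Lemma~\ref{lem:orbit}. So it is killed by the ideal of the reduced orbit $\bO=\sG/\sG_\xi$. It thus corresponds to a $\sG_\xi$-equivariant $\cA_\xi$-bimodule $L_y^\xi$, which is zero or simple.

\textbf{Step 1.} On either side, $\cA_\xi$ acts on a simple equivariant bimodule through a $\sG_\xi$-simple quotient.

For a maximal ideal $\fm$ of $\cA_\xi$, the largest stable ideal $\fm'\subseteq\fm$ is the kernel of $\cA_\xi\to(\cA_\xi/\fm)\otimes\kk[\sG_\xi]$. The intersection of the ideals $g\fm$, for $g\in\sG_\xi(\kk)$, is nilpotent modulo $\fm'$. So these are the only maximal ideals containing $\fm'$, and $\cA_\xi/\fm'$ is $\sG_\xi$-simple. Some product of the ideals $\fm'$ is zero, so one of them kills the given bimodule.

\textbf{Step 2.} We show that $L_y^\xi=0$ for $y<J$.

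Let $x\in J$ and $P\in\cH$, and let $L_y$ be a composition factor of $P\otimes L_x$ with $L_y^\xi\neq0$. By Step~1, $L_x^\xi$ is a right module over a $\sG_\xi$-simple quotient of $\cA_\xi$. So is $L_y^\xi$, and it is faithful because its annihilator is stable. Hence $L_x^\xi$ is a subquotient of a sum of copies of $L_y^\xi$, as a non-equivariant right module.

The functor $-\otimes_{\cA}\Phi(F)$ is exact. It does not kill $L_x^\xi$, because $L_x\otimes F$ has a composition factor in $J$. So $L_y\otimes F\neq0$, which forces $y\in J$. The same argument applies to $L_x\otimes P$. Every $y\leq J$ is reached from $J$ by two such steps, and if $L_y^\xi\neq0$ then the intermediate simple object also has nonzero fibre. This proves the claim.

\textbf{Step 3.} By Step~2, restriction to $\fg^*\setminus\partial$ gives an exact faithful monoidal functor on $\cC$. By Lemma~\ref{lem:orbit}, it is full with closed image on the objects killed by the right action of $R_+$. These include all objects of $\cT$, since $R_+$ kills the simple object $D$. The image of $D$ corresponds to a quotient $A$ of $\cA_\xi$ which is simple as an equivariant bimodule. This proves (a).

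For (b), let $w\in\cL$. By Step~1, $L_w^\xi$ is a right module over a $\sG_\xi$-simple algebra. This algebra is a quotient of the image of $\one/R_+\in\cC$. So it comes from a simple quotient $D_{\cL}$ of the unit, and $L_w$ is a right $D_{\cL}$-module. The category of right $D_{\cL}$-modules is closed, stable and simple by Lemma~\ref{lem:reduction}. By \eqref{eq:adj}, its simple objects are indexed by one left cell, which must be $\cL$.

Write $D_{\cL}\cong L_c$. By symmetry, the simple left modules are indexed by the right cell of $c$. Both $B_c\otimes L_c$ and $L_c\otimes B_c$ surject onto $L_c\otimes L_c=L_c$. By \eqref{eq:adj} this gives $c^{-1}\leq_Rc$ and $c^{-1}\leq_Lc$. So $c^{-1}\in\cL$, and the right cell of $c$ is $\cL^{-1}$.
\end{proof}

\section{The finite group scheme of a $p$-cell}

\subsection{A Galois argument}

\begin{conv}[Realisations]
Let $\cT$ be any finite tensor category. A \emph{realisation} of $\cT$ consists of an affine group scheme $Q$ of finite type, a finite-dimensional $Q$-simple algebra $A$, and an exact, fully faithful monoidal functor from $\cT$ to $Q$-equivariant $A$-bimodules. We identify $V\in\cT$ with its image. By rigidity it is projective on either side, so $A\lmod$ is a $\cT$-module category.
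\end{conv}

The first lemma is modelled on Block's theorem on differentiably simple rings \cite{Bl}.

\begin{lemma}\label{lem:block}
Given a realisation, we can replace $Q$ by a closed subgroup scheme $Q'$ with $Q/Q'$ finite, and $A$ by a quotient, to get a realisation in which $A\lmod$ is simple over $\cT$.
\end{lemma}
\begin{proof}
Call an ideal $I\subseteq A$ \emph{invariant} if $IV=VI$ for all $V\in\cT$. By rigidity, this means that $(A/I)\lmod$ is stable under $\cT$. Choose a maximal proper invariant ideal $I$. Then $\cM=(A/I)\lmod$ is simple, so $\cE=\cT^*_{\cM}$ has a simple unit by Lemma~\ref{lem:tensor}(b).

Let $Q'$ be the scheme-theoretic stabiliser of $I$. Then $Y=Q/Q'$ is a subscheme of a Grassmannian of $A$. Its closed points are distinct maximal invariant ideals, so they are pairwise comaximal. Hence $Y$ is finite. Let $\mathcal I\subseteq A\otimes\kk[Y]$ be the universal ideal. We claim that
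\[
A\longrightarrow A'=(A\otimes\kk[Y])/\mathcal I
\]
is an isomorphism. It is injective because $A$ is $Q$-simple.

By the Chinese remainder theorem and translation, it suffices to prove surjectivity onto the factor of $A'$ at the base point of $Y$. Let $\mathfrak p$ be the maximal ideal of that point. Since $\mathfrak p$ is nilpotent on this factor, it suffices to show that the induced map
\begin{equation}\label{eq:tangent}
I/I^2\longrightarrow(A/I)\otimes\mathfrak p/\mathfrak p^2
\end{equation}
is surjective.

A tangent vector $v$ to $Y$ is a first-order deformation of the ideal $I$, and is classified by a bimodule map $f_v\colon I/I^2\to A/I$. The assignment $v\mapsto f_v$ is linear and injective, and up to sign the $f_v$ are the components of \eqref{eq:tangent}. The identifications
\[
I\otimes_AV=IV=VI=V\otimes_AI
\]
make $I/I^2$ an object of $\cE$. The deformed ideal is still invariant, as it is locally a translate of $I$ by a point of $Q$. So $f_v\otimes\mathrm{id}_V$ and $\mathrm{id}_V\otimes f_v$ classify the same deformation of the subspace $IV\subseteq V$. Thus $f_v$ is a morphism in $\cE$ from $I/I^2$ to the unit. Linearly independent morphisms to a simple object are jointly surjective. This proves the claim.

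It follows that $V=A'\otimes_AV=(V\otimes\kk[Y])/\mathcal IV$ for $V\in\cT$. As $\mathcal IV=V\mathcal I$, the central subalgebra $\kk[Y]\subseteq A$ acts in the same way on both sides of $V$. So $A$ is a $Q$-equivariant sheaf of algebras on $Q/Q'$, and the objects of $\cT$ are equivariant sheaves of bimodules. Taking the fibre at the base point is an equivalence from $Q$-equivariant sheaves to $Q'$-modules. Hence $A/I$ is $Q'$-simple, and $V\mapsto V/IV$ is a realisation.
\end{proof}

\begin{lemma}\label{lem:galois}
Consider a realisation in which $\cM=A\lmod$ is simple over $\cT$. Then $\cT^*_{\cM}\simeq\Coh(\Gamma,\omega)$ for a finite quotient $\Gamma$ of $Q$ and some $\omega\in Z^3(\Gamma,\mathbb G_m)$.
\end{lemma}
\begin{proof}
Put $\cE=\cT^*_{\cM}$. Let $\Coh_f(Q)$ be the rigid category of finite length sheaves on $Q$ under convolution. For $N\in\Coh_f(Q)$ and $m\in\cM$, let $A$ act on $N\otimes m$ through the coaction $A\to\kk[Q]\otimes A$. The coaction on $V\in\cT$ gives an isomorphism
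\begin{equation}\label{eq:commute}
V\otimes_A(N\otimes m)\cong N\otimes(V\otimes_Am).
\end{equation}
This defines an exact monoidal functor $\Psi\colon\Coh_f(Q)\to\cE$.

\textbf{Step 1.} We show that $\Psi$ is surjective.

Let $\cE'\subseteq\cE$ be the tensor subcategory of subquotients of its image. The algebra $\kk[Q]$ embeds in the product of its finite-dimensional quotients. This has two consequences. First, a closed subcategory of $\cM$ is $\cE'$-stable only if its ideal is $Q$-stable, so $\cM$ is simple over $\cE'$. Second, a bimodule map $V\to V'$ which is compatible with \eqref{eq:commute} for all $N$ is $Q$-equivariant, and so comes from $\cT$. Therefore
\[
\cT\simeq\cE^*_{\cM}\longrightarrow(\cE')^*_{\cM}
\]
is fully faithful. By Lemma~\ref{lem:tensor}(c) and (d), it is an equivalence. So $\cE'$ and $\cE$ have the same Frobenius--Perron dimension, and $\cE'=\cE$.

\textbf{Step 2.} We identify $\cE$ with modules over a commutative bialgebra.

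The objects $\Psi(\delta_g)$ are invertible, and by Step~1 they exhaust the simple objects of $\cE$. So Frobenius--Perron dimension equals length in $\cE$. Thus $\cE$ has a quasi-fibre functor $\Upsilon$, whose value on an object has dimension equal to its length \cite[Proposition 2.6]{EO}. It identifies $\cE$ with the modules over the quasi-Hopf algebra $\mathsf K=\End(\Upsilon)$.

The exact functor $\Upsilon\Psi$ is one-dimensional on each $\delta_g$, so it is isomorphic to the functor of global sections. We get an algebra map
\[
\mathsf K\longrightarrow\End(\Upsilon\Psi)=\prod_{g\in Q(\kk)}\widehat{\cO}_{Q,g},
\]
which is injective by Step~1. In particular, $\mathsf K$ is commutative. The map respects coproducts up to conjugation by a twist, and this conjugation is trivial by commutativity. So $\mathsf K$ is a bialgebra, with coproduct induced by the multiplication of $Q$. The associator is a $3$-cocycle $\omega\in(\mathsf K^{\otimes3})^\times$.

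\textbf{Step 3.} We show that $\mathsf K\subseteq\kk[Q]$.

The space $\Hom_{\cE}(\Psi(\delta_g),\one)$ is cut out of $A$ by linear equations which depend regularly on $g$. So the elements $g$ with $\Psi(\delta_g)\cong\one$ form a closed subgroup of finite index in $Q(\kk)$. It contains the reduced identity component $Q_1$.

The completed local rings of $Q_1$ are domains, and $\mathsf K$ is finite-dimensional. So $\mathsf K$ maps to each of them through a character, and this character is the counit. By the formula for the coproduct, the elements of $\mathsf K$ are invariant under right translation by $Q_1$, both by its points and infinitesimally. They therefore descend to the finite scheme $Q/Q_1$.

So $\mathsf K$ is a finite-dimensional subbialgebra of $\kk[Q]$, and hence a Hopf subalgebra. Take $\Gamma=\operatorname{Spec}\mathsf K$.
\end{proof}

\subsection{The classification}

\begin{theorem}[The finite group scheme of a $p$-cell]\label{thm:main}
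Let $p$ be any prime and let $J$ be a two-sided $p$-cell of a finite Weyl group. There are a nilpotent element $\xi\in\fg^*$, a closed subgroup scheme $Q\subseteq\sG_\xi$ with $\sG_\xi/Q$ finite, a finite quotient $\Gamma$ of $Q$ and a cocycle $\omega\in Z^3(\Gamma,\mathbb G_m)$ such that the following hold.
\begin{enumerate}
\item The tensor category $\cT$ of $J$ is Morita equivalent to $\Coh(\Gamma,\omega)$.
\item The equivalence classes of simple $2$-representations of $\cH$ with apex $J$ are in bijection with the conjugacy classes of pairs $(H,\psi)$, where $H\subseteq\Gamma$ is a closed subgroup scheme and $d\psi=\omega|_H$.
\item Each left $p$-cell $\cL\subseteq J$ determines a pair $(H_{\cL},\psi_{\cL})$. For two left $p$-cells $\cL,\cL'\subseteq J$, the set $\cL^{-1}\cap\cL'$ is in bijection with the isomorphism classes of simple $(\kk^{\psi_{\cL}}H_{\cL},\kk^{\psi_{\cL'}}H_{\cL'})$-bimodules in $\Coh(\Gamma,\omega)$.
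\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thm:restriction}(a) gives a realisation of $\cT$ with group scheme $\sG_\xi$. Lemmas~\ref{lem:block} and~\ref{lem:galois} then give $Q$, $\Gamma$, $\omega$ and (a). Part (b) follows from (a), Lemma~\ref{lem:reduction}, Lemma~\ref{lem:tensor}(b) and Theorem~\ref{thm:gelaki}.

For (c), let $(H_{\cL},\psi_{\cL})$ be the pair of the simple $2$-representation $\cC_{D_{\cL}}$. By \eqref{eq:fun} and Theorem~\ref{thm:restriction}(b), the simple objects of $\Fun_{\cH}(\cC_{D_{\cL}},\cC_{D_{\cL'}})$ are indexed by $\cL^{-1}\cap\cL'$. The correspondences used in (b) identify these with the simple module functors over $\Coh(\Gamma,\omega)$, that is, with the simple bimodules.
\end{proof}

\begin{remark}
The simple bimodules in (c) are indexed by a double coset $H_{\cL}(\kk)\,g\,H_{\cL'}(\kk)$ together with an irreducible projective representation, for a specified cocycle, of $H_{\cL}\cap gH_{\cL'}g^{-1}$; see \cite{GS}. This is the form of Lusztig's parametrisation of a KL cell.
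\end{remark}

\begin{remark}
The finite group $\Gamma(\kk)$ is a subquotient of the component group of $\sG_\xi$. If $\sG_\xi$ is smooth, then $\Gamma$ is an ordinary finite group, and there are finitely many simple $2$-representations with apex $J$.
\end{remark}

\section{The top cell and the subregular cells}

Parts (b) and (c) of Theorem~\ref{thm:main} hold for any $(\Gamma,\omega)$ which satisfies (a). We now find such data at the two ends of the cell order. Let $G\supseteq B\supseteq T$ be the complex reductive group of our root datum, with a Borel subgroup and a maximal torus.

\begin{theorem}[The top cell]\label{thm:top}
For $J=\{w_0\}$ one has $\cT\simeq\Coh(\Gamma,1)$, where $\kk[\Gamma]$ is a graded Hopf algebra with underlying algebra $\mathrm{CH}^\bullet(G)\otimes\kk$. In particular:
\begin{enumerate}
\item There are exactly two simple $2$-representations with apex $\{w_0\}$ in type $G_2$ for $p=2$, in type $F_4$ for $p=2,3$, and in type $E_8$ for $p=5$.
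\item There are infinitely many in type $E_8$ for $p=3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Identify $\cH$ with parity sheaves on $B\backslash G/B$ \cite{RW}. Then $B_{w_0}$ is the constant sheaf, with endomorphism ring $H_T^\bullet(G/B;\kk)$. The functor $\Hom(B_{w_0},-)$ is equivariant cohomology, which is a monoidal functor to $R$-bimodules. It identifies $\cC$ with the modules over $H_T^\bullet(G/B;\kk)/(R^W_+)$, and $D$ with $\kk$. So it restricts to a fibre functor on $\cT$, whose endomorphism algebra is
\[
\kk\otimes_RH_T^\bullet(G/B;\kk)\otimes_R\kk=\mathrm{CH}^\bullet(G)\otimes\kk .
\]
For this equality, and for the following values, see \cite{Kac}.

In (a) the algebra is $\kk[x]/(x^p)$. In (b) it is $\kk[x,y]/(x^3,y^3)$, with $x$ and $y$ of codimension $4$ and $10$. The generators are primitive for degree reasons, so $\Gamma=\alpha_p$ and $\Gamma=\alpha_3\times\alpha_3$ respectively. The first has two subgroup schemes, and its central extensions by $\mathbb G_m$ split \cite[\S23, Lemma 1]{Mu}. The second has a projective line of subgroup schemes, and $\Gamma(\kk)$ is trivial.
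\end{proof}

\begin{remark}
The top cell is strongly regular. So the familiar uniqueness of simple $2$-representations with a strongly regular apex, recalled in \cite[Section 2]{Mi}, needs a restriction on the characteristic. An elementary instance is the additive closure of the trivial and regular modules of $\mathbb Z/p$. It acts simply both on vector spaces and on all $\mathbb Z/p$-modules.
\end{remark}

\begin{theorem}[The subregular cells]\label{thm:subreg}
Let $W$ be of type $B_n$ or $C_n$ and let $p=2$. Of the two subregular $p$-cells, the strongly regular one has $\Gamma=1$ and is the apex of one simple $2$-representation. The other has $\Gamma=\mathbb Z/2$ and is the apex of exactly two.
\end{theorem}
\begin{proof}
By \cite[Theorem 3.11]{MRT}, each of the two cells contains a simple reflection $s$. For its left cell $\cL$, the set $\cL\cap\cL^{-1}$ has one element in the first case and two in the second. Take $D=D_{\cL}$, so that this set indexes the simple objects of $\cT$.

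Each $y\in\cL\cap\cL^{-1}$ has $s$ as a left descent, so $B_s\otimes B_y\cong B_y^{\oplus2}$. By \eqref{eq:adj}, the only simple object of $\cT$ occurring in $B_s\otimes D$ is $D$. The projective cover $P$ of $L_s$ in $\cT$ is a quotient of $B_s\otimes D$. So $L_s=D$, and $P$ has length $\dim\Hom(B_s,P)$. This space is a cyclic module over $\End(B_s)=R\otimes_{R^s}R$, killed by $R_+$ on both sides. Hence $P=D$. The unit of $\cT$ is thus projective, and $\cT$ is semisimple. This settles the first case.

In the second case the other simple object $V$ satisfies $V\otimes V\cong\one\oplus V^{\oplus m}$. Let $a$ be its Frobenius--Perron dimension. Then $\cT$ has dimension $2+ma$, which is an integer by Theorem~\ref{thm:main}(a). As $a^2=1+ma$, this forces $m=0$. In characteristic two, the groups $H^2(\mathbb Z/2,\kk^\times)$ and $H^3(\mathbb Z/2,\kk^\times)$ vanish. So $\cT\simeq\Coh(\mathbb Z/2,1)$, and there are exactly two pairs.
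\end{proof}

\end{document}
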